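\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pd}{\partial}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\odd}{C^\infty_{\mathrm{odd}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On stable discretely self-similar and chaotic blowup for corotational wave maps into nearly round spheres}
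\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider corotational wave maps from $(1+3)$-dimensional Minkowski spacetime into a rotationally symmetric three-sphere. For the round metric, generic blowup is conjectured to be asymptotically self-similar. We prove that this fails for smooth metrics arbitrarily close to the round one in $C^2$. In fact, up to a small perturbation and a fast rotation, every flow on a closed manifold occurs as the asymptotic dynamics of an open set of blowup solutions in similarity coordinates. In particular, there are nearly round spheres with stable discretely self-similar blowup and nearly round spheres with stable chaotic blowup. The construction rests on a delayed feedback from thin layers near the light cone of the singularity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper is about wave maps from Minkowski spacetime $\RR^{1,3}$ into the three-sphere with a metric
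\[
\mathrm{d}u^2+g(u)^2\,\mathrm{d}\theta^2,\qquad u\in[0,\pi],
\]
where $\mathrm{d}\theta^2$ is the round metric of $\mathbb{S}^2$. A map is \emph{corotational} if it has the form $(t,r,\theta)\mapsto(u(t,r),\theta)$ in polar coordinates. The wave maps equation then reduces to
\begin{equation}\label{WM}
\pd_t^2u-\pd_r^2u-\frac2r\pd_ru+\frac{K(u)}{r^2}=0,\qquad K=(g^2)'.
\end{equation}
This equation is scaling invariant and energy-supercritical. The round sphere corresponds to $g=\sin$.

\subsection{Self-similar blowup and the universality conjecture}
For the round sphere, \eqref{WM} has the blowup solution
\[
u(t,r)=f_0\Big(\frac r{T-t}\Big),\qquad f_0(\rho)=2\arctan\rho,
\]
due to Shatah \cite{Sh} and Turok and Spergel \cite{TS}. On the basis of numerical evidence, Bizo\'n, Chmaj and Tabor \cite{BCT} conjectured that generic blowup converges to this solution after rescaling, see also \cite{BB}. Its stability was proved in \cite{D11,DSA,CDX}. Donninger and Ostermann \cite{DO} extended the stability to regions that approach the future light cone of the singularity, and Donninger and Moscatelli \cite{DM} removed the symmetry assumption.

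All results so far suggest that this picture does not depend much on the target. Self-similar blowup exists for a large class of rotationally symmetric manifolds \cite{STZ,CSTZ,Ge}. It is stable for certain negatively curved targets in high dimensions \cite{DG}, and Donninger, Sch\"orkhuber and Wittenstein \cite{DSW} proved that stable self-similar blowup persists under small smooth deformations of the round sphere.

The conjecture contains the claim that generic blowup becomes self-similar at all. For subconformal wave equations, statements of this kind come from a Lyapunov functional in similarity coordinates \cite{MZ}. No such functional is known for \eqref{WM}. We show that in general there is none, and that stable blowup can be as complicated as an arbitrary dynamical system, even if the curvature of the target is almost constant.

\subsection{Statement and discussion of the main results}
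\begin{definition}
A metric as above is \emph{$\varepsilon$-round} if $g\in C^\infty([0,\pi])$ is positive on $(0,\pi)$, equals $\sin$ on $[0,1]\cup[\pi-1,\pi]$, and satisfies $\|g^2-\sin^2\|_{C^2}<\varepsilon$.
\end{definition}
Such a metric is smooth on $\mathbb{S}^3$, and its sectional curvatures are $1+O(\varepsilon)$.

Let $\cH^k_R$ be the space of pairs $(w_1,w_2)$ of functions on $[0,R]$ such that
\[
\big(|x|^{-1}w_1(|x|),\,|x|^{-1}w_2(|x|)\big)\in H^k(\mathbb{B}^5_R)\times H^{k-1}(\mathbb{B}^5_R).
\]
We write $\cH^k=\cH^k_1$ and take initial data $\mathbf{d}=(u,\pd_tu)|_{t=0}$ in $\cH^4_2$. For a solution $u$ in the cone $\{0\le t<T,\ r\le T-t\}$, the \emph{rescaled solution} is
\[
\mathbf{u}_T(\tau)(\rho)=\big(u,\,(T-t)\pd_tu\big)\big(t,(T-t)\rho\big),\qquad t=T-T\ee^{-\tau},\quad\rho\in[0,1].
\]
We say that $u$ \emph{blows up at the self-similar rate at time $T$} if $1\le(T-t)\pd_ru(t,0)\le3$ for $0\le t<T$. The solution is self-similar if $\mathbf{u}_T$ is constant in $\tau$, and \emph{discretely self-similar} if $\mathbf{u}_T$ is periodic and nonconstant.

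\begin{theorem}[Stable discretely self-similar blowup]\label{ThmDSS}
Let $\varepsilon,\Omega>0$. There is an $\varepsilon$-round metric with the following properties.
\begin{enumerate}
\item Eq.~\eqref{WM} has a smooth self-similar solution $f(\frac r{1-t})$, where $f$ increases from $0$ to $\frac\pi2$ on $[0,1]$. It also has a smooth discretely self-similar solution with blowup time $1$, whose rescaling $\mathbf{\Phi}$ has minimal period within $\varepsilon$ of $2\pi/\Omega$.
\item There are $\omega>0$, an open set $\mathcal{U}\subset\cH^4_2$ containing all data that agree on $[0,1]$ with those of these two solutions, and an open dense subset $\mathcal{U}'\subset\mathcal{U}$ such that the following holds. Each solution with data in $\mathcal{U}'$ blows up at the self-similar rate at some time $T$, and for some $\tau_0\in\RR$,
\[
\|\mathbf{u}_T(\tau)-\mathbf{\Phi}(\tau+\tau_0)\|_{\cH^3}=O(\ee^{-\omega\tau}).
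\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Arbitrary dynamics in stable blowup]\label{ThmUniv}
Let $X$ be a smooth vector field on a closed manifold $M$ and let $\varepsilon>0$. There are an $\varepsilon$-round metric, $n\in\mathbb{N}$, $\Omega\in(0,\infty)^n$, $\delta,\omega>0$, a $C^1$ embedding $\mathbf{E}:M\times\TT^n\to\cH^3$, and a vector field $Y$ on $M\times\TT^n$ with
\[
\|Y-(X,0)\|_{C^1}<\varepsilon,
\]
such that the flow $\Psi_\tau$ of $(0,\Omega)+\delta Y$ has no fixed points and the following holds.
\begin{enumerate}
\item For each $x\in M\times\TT^n$, the curve $\tau\mapsto\mathbf{E}(\Psi_\tau(x))$ is the rescaling of a smooth solution of \eqref{WM}.
\item There are a nonempty open set $\mathcal{U}\subset\cH^4_2$, a continuous function $T$ on $\mathcal{U}$, and a continuous open surjection $x_\infty:\mathcal{U}\to M\times\TT^n$ such that the solution with data $\mathbf{d}\in\mathcal{U}$ blows up at the self-similar rate at time $T=T(\mathbf{d})$ and
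\[
\big\|\mathbf{u}_T(\tau)-\mathbf{E}\big(\Psi_\tau(x_\infty(\mathbf{d}))\big)\big\|_{\cH^3}=O(\ee^{-\omega\tau}).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Stable chaotic blowup]\label{CorChaos}
For every $\varepsilon>0$ there are an $\varepsilon$-round metric, an open set $\mathcal{U}$ and a flow $\Psi_\tau$ as in Theorem \ref{ThmUniv}, and $c>0$, with the following properties. Every orbit of $\Psi_\tau$ has a positive Lyapunov exponent. Every $\mathbf{d}\in\mathcal{U}$ is the limit of data $\mathbf{d}^i$ with the same blowup time $T$, and with $\mathbf{d}^i-\mathbf{d}$ smooth, such that
\[
\|\mathbf{u}^i_T(\tau_i)-\mathbf{u}_T(\tau_i)\|_{\cH^3}\ge c\qquad\text{for some }\tau_i\to\infty.
\]
\end{corollary}

\begin{remark}
By finite speed of propagation, these statements give open sets of smooth finite energy data on all of $\RR^3$. In Theorem \ref{ThmDSS}, generic perturbations of the self-similar solution still blow up at the self-similar rate, but they do not converge to any self-similar profile.
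\end{remark}

\begin{remark}
The conjecture for the round sphere itself remains open. Our results show that it cannot be proved by an argument that is stable under $C^2$-small changes of the metric, for example one that uses only curvature pinching. There is no conflict with \cite{DSW}, because our perturbations are not small in $C^{2,\alpha}$ for any $\alpha>0$.
\end{remark}

\begin{remark}
The metric in Theorem \ref{ThmUniv} depends on $X$, and the attractor lies in a very small neighborhood of a self-similar solution. Stability is proved in the corotational class, which is the setting of the conjecture.
\end{remark}

\subsection{Related work}
Discretely self-similar solutions are known from Choptuik's numerical study of critical collapse \cite{Ch}. Glogi\'c, Hilditch and Wallauch \cite{GHW} constructed such solutions for a wave maps type equation and analyzed their stability. Limit cycles and strange attractors in similarity coordinates are discussed as possible scenarios by Eggers and Fontelos \cite{EF}, and chaotic blowup has been observed numerically in a model of the Euler equations \cite{CM}. We are not aware of an earlier proof of stable chaotic blowup for a wave equation.

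The realization of prescribed vector fields on center manifolds goes back to work on parabolic equations by Pol\'a\v{c}ik \cite{Po}. The idea of using a neural network with fast and slow variables for this purpose is due to Vakulenko \cite{Va}. Tao \cite{Ta} studied a related universality question for potential wells and nonlinear wave systems. In our problem, the only freedom is one function of one variable, which has to stay close to $\sin$. The spectral picture in Section \ref{SecLin} resembles that of equations with a long delay \cite{LWY}. The functional setting, and the removal of the time translation mode by adjusting $T$, follow \cite{D11,DO}.

\subsection{Notation}
We write $\odd$ for the restrictions to $[0,1]$ of smooth odd functions on $\RR$. We identify $\rho\in[0,1]$ with $y\in[0,\infty]$ through $\rho=\tanh y$. Primes on $f$, $P$ and other functions of $y$ denote $\pd_y$, and
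\[
\widehat h(\lambda)=\int h(y)\ee^{-2\lambda y}\dd y.
\]
A family $(z_\nu)$ indexed by a symmetric subset of $\RR$ is \emph{symmetric} if $z_{-\nu}=\overline{z_\nu}$.

\section{The blowup problem in similarity coordinates}
\subsection{The evolution equation}
The rescaled solution satisfies $\pd_\tau\mathbf{u}=\mathbf{L}_0\mathbf{u}+\mathbf{F}(\mathbf{u})$, where
\[
\mathbf{L}_0\mathbf{u}=\begin{bmatrix}-\rho\pd_\rho u_1+u_2\\ \pd_\rho^2u_1+\frac2\rho\pd_\rho u_1-\frac2{\rho^2}u_1-\rho\pd_\rho u_2-u_2\end{bmatrix},\qquad
\mathbf{F}(\mathbf{u})=\begin{bmatrix}0\\ \rho^{-2}(2u_1-K(u_1))\end{bmatrix}.
\]
After division by $\rho$, the operator $\mathbf{L}_0$ describes the free radial wave flow in five space dimensions. By \cite[Proposition 3.1]{DO}, it generates a semigroup $\mathbf{S}_0$ on each $\cH^k$, $k\ge3$, with $\|\mathbf{S}_0(\tau)\|\le C_k\ee^{-\tau/2}$. The function $(2u-K(u))/u^3$ is smooth and even, and $H^k(\mathbb{B}^5_1)$ is an algebra for $k\geq3$. Hence
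\begin{equation}\label{smoothing}
\mathbf{F}:\cH^k\to\cH^{k+1}\quad\text{is smooth for }k\ge3.
\end{equation}
In particular, smooth data have smooth solutions as long as these exist in $\cH^3$.

A self-similar solution is an equilibrium $\mathbf{f}=(f,\rho\pd_\rho f)$, where the profile $f\in\odd$ solves
\begin{equation}\label{profile}
(\sinh^2y\,f')'=K(f).
\end{equation}
Let $\mathbf{L}=\mathbf{L}_0+\mathbf{F}'(\mathbf{f})$ on $\cH^3$, and put
\[
\cL_\lambda=-(1-\rho^2)\Big(\pd_\rho^2+\frac2\rho\pd_\rho\Big)+2\lambda\rho\pd_\rho+\lambda(\lambda+1)+\frac{K'(f)}{\rho^2}.
\]

\begin{lemma}\label{LemSemigroup}
For $a<\frac12$, the spectrum of $\mathbf{L}$ in $\{\Re\lambda\ge-a\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup is $O(\ee^{-a\tau})$ on the complementary spectral subspace. The generalized eigenfunctions lie in $\odd\times\odd$. For $\Re\lambda>-\frac12$ and $S\in\odd$, the solutions of $(\lambda-\mathbf{L})\mathbf{w}=(0,S)$ are the pairs $(w,(\lambda+\rho\pd_\rho)w)$ with $w\in\odd$ and $\cL_\lambda w=S$.
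\end{lemma}
\begin{proof}
By \eqref{smoothing}, $\mathbf{F}'(\mathbf{f})$ is compact on $\cH^3$. So the essential growth bound is at most $-\frac12$, which gives the first assertion, see \cite[Sections IV.2 and V.3]{EN}. If $(\lambda-\mathbf{L})\mathbf{w}$ is smooth, then $(\lambda-\mathbf{L}_0)\mathbf{w}\in\cH^{k+1}$ whenever $\mathbf{w}\in\cH^k$. Hence $\mathbf{w}$ is smooth by induction. Eliminating $w_2$ gives $\cL_\lambda$.
\end{proof}

We use one nontrivial fact about the round sphere, the \emph{mode stability} of $f_0$: for $K(u)=\sin2u$ and $f=f_0$, the only eigenvalue of $\mathbf{L}$ with $\Re\lambda\ge0$ is $\lambda=1$. See \cite{CDX} and \cite[Proposition 3.4]{DO}.

\subsection{Prescribing the profile}
We choose the profile first and read off the metric from \eqref{profile}. Note that $f_0'=2/\cosh2y$. Put
\[
\psi_0=\sinh^2y\,f_0'=1-\frac1{\cosh2y},\qquad V_0=\frac{2\cos2f_0}{\sinh^2y},\qquad\mathcal{T}=\tfrac14(\pd_y-2)^2(\pd_y-4).
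\]
Integration by parts shows that for $P\in C_c^\infty$,
\begin{equation}\label{That}
\widehat{\mathcal{T}P}(\lambda)=2(\lambda-1)^2(\lambda-2)\widehat P(\lambda).
\end{equation}

\begin{lemma}\label{LemProfile}
Let $P\in C_c^\infty((2,\infty))$ be real with $\|P\|_{C^5}$ small. Then $f=f_0+\ee^{-4y}P$ solves \eqref{profile} for a $C\|P\|_{C^5}$-round metric, which depends smoothly on $P$. With $\psi=\sinh^2y\,f'>0$, we have
\[
V\coloneqq\frac{K'(f)}{\sinh^2y}=\frac{\psi''}\psi=V_0+\ee^{-2y}p,
\]
where $\operatorname{supp}p\subset\operatorname{supp}P$ and
\begin{equation}\label{papprox}
\sum_{i\le2}|\pd_y^i(p-\mathcal{T}P)|\le C\ee^{-2y}\sum_{i\le5}|\pd_y^iP|.
\end{equation}
\end{lemma}
\begin{proof}
For small $P$ we have $f'>0$. So $f$ maps $\rho\in[0,1]$ diffeomorphically onto $[0,\frac\pi2]$, and \eqref{profile} defines a smooth function $K$ on this interval. It equals $\sin2u$ on $[0,1]$ and near $\frac\pi2$. Extend $K$ to an odd $\pi$-periodic function and set $g(u)^2=\int_0^uK$.

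Differentiating \eqref{profile} gives $V=\psi''/\psi$. Hence
\[
V-V_0=\frac{(\psi-\psi_0)''-V_0(\psi-\psi_0)}\psi,\qquad\psi-\psi_0=\tfrac14\ee^{-2y}(1-\ee^{-2y})^2(P'-4P).
\]
Since $V_0$ and $\psi-1$ are $O(\ee^{-2y})$ together with their derivatives, \eqref{papprox} follows. Finally,
\begin{equation}\label{Kprime}
K'(f)=2\cos2f_0+\tfrac14(1-\ee^{-2y})^2p.
\end{equation}
Thus $K'(u)-2\cos2u=O(\|P\|_{C^5})$, and we integrate twice.
\end{proof}

\subsection{Outline of the proof}
The change of the potential at $y$ reflects outgoing waves back to the center. The reflected wave is amplified by a factor $\ee^{2y}$ as it focuses, which compensates the factor $\ee^{-2y}$ in $V-V_0$. So a small $p$ with long support acts like a delayed feedback of order one. In Section \ref{SecLin}, we use a layer $L\le y\le2L$ of this kind to place eigenvalues at any finite set of points on the imaginary axis, while the rest of the spectrum stays stable, apart from $\lambda=1$.

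In Section \ref{SecNonlin}, we add a second layer at $y\approx4L$. It is too weak to affect the spectrum, but it dominates $K''$ and $K'''$, and it lets us prescribe a large class of cubic normal forms. Appendix \ref{App} shows that this class contains arbitrary dynamics. Section \ref{SecProof} returns to the Cauchy problem.

\section{Spectral analysis of the linearized flow}\label{SecLin}
\subsection{The Evans function}
Let $P$ be as in Lemma \ref{LemProfile} and write $\kappa=\lambda-1$. A computation shows that
\begin{equation}\label{Liouville}
w=\frac{\cosh^\lambda y}{\sinh y}\,v\qquad\Longrightarrow\qquad\cL_\lambda w=\frac{\cosh^{\lambda+2}y}{\sinh y}\big(-v''+Vv+\kappa^2v\big).
\end{equation}
We single out two solutions of $-v''+Vv+\kappa^2v=0$. A superscript or subscript $0$ refers to the case $P=0$.

Since $V-2/y^2$ is bounded near $y=0$, there is a unique solution $\phi_\lambda\sim y^2$ at the origin. It is an entire function of $\kappa^2$.

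The potential $V_0=\sum_{i\ge1}v_i\ee^{-2iy}$ is analytic in $\ee^{-2y}$ on the unit disc, with $v_1=-8$. For $\Re\lambda>-\frac12$, let
\[
j^0_\lambda=\sum_{m\ge0}a_m\ee^{-(\kappa+2m)y},\qquad a_0=\frac\lambda{\lambda+1},\qquad4m(m+\kappa)a_m=\sum_{i=1}^mv_ia_{m-i}.
\]
Then $a_1=-2/(\lambda+1)$, and $j^0_\lambda$ is a nonzero solution for $V_0$ that is holomorphic in $\lambda$. In the strip $-\frac14\le\Re\lambda\le\frac32$, the recursion gives $|a_m|\lesssim2^m/(1+|\lambda|)$ for $m\ge1$. Hence, for $y\ge1$,
\begin{equation}\label{jost}
\Big|\ee^{\kappa y}j^0_\lambda-\frac\lambda{\lambda+1}\Big|+|(\ee^{\kappa y}j_\lambda^0)'|\lesssim\frac{\ee^{-2y}}{1+|\lambda|}.
\end{equation}
Let $j_\lambda$ be the solution for $V$ that equals $j^0_\lambda$ to the right of $\operatorname{supp}P$. Let $A_\lambda$ and $B_\lambda$ be the functions $w$ that correspond to $\phi_\lambda$ and $j_\lambda$ in \eqref{Liouville}. The \emph{Evans function} is
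\[
D(\lambda)=j_\lambda\phi_\lambda'-j_\lambda'\phi_\lambda.
\]
Differentiating the Wronskian of $j^0_\lambda$ and $\phi_\lambda$ in $y$ gives
\begin{equation}\label{Dformula}
D(\lambda)=D_0(\lambda)+\int\ee^{-2y}p\,j^0_\lambda\phi_\lambda\dd y.
\end{equation}

\begin{lemma}\label{LemEvans}
The eigenvalues of $\mathbf{L}$ with $\Re\lambda>-\frac12$ are the zeros of $D$, and simple zeros are algebraically simple eigenvalues. We have $D(1)=0$, $D_0'(1)\neq0$, and $D(\lambda)\ne0$ for $\Re\lambda>1$.
\end{lemma}
\begin{proof}
Near $\rho=0$ and $\rho=1$, the equation $\cL_\lambda w=0$ is that of the round sphere. The Frobenius exponents at $\rho=0$ are $1$ and $-2$, so the solutions that are smooth there are the multiples of $A_\lambda$. The exponents at $\rho=1$ are $0$ and $1-\lambda$. The second is a nonnegative integer only for $\lambda\in\{0,1\}$. In both cases one solution contains a logarithm, for $\lambda=0$ because $v_1\ne0$. So the solutions that are smooth at $\rho=1$ are the multiples of $B_\lambda$. By Lemma \ref{LemSemigroup}, the eigenvalues are the zeros of $D$, and they are geometrically simple.

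Let $A_\lambda=cB_\lambda$. A Jordan chain gives $w\in\odd$ with $\cL_\lambda w=-(\pd_\lambda\cL_\lambda)A_\lambda$. Then $w-\pd_\lambda A_\lambda$ and $w-c\,\pd_\lambda B_\lambda$ solve the homogeneous equation and are smooth at $0$ and $1$, respectively. So $\pd_\lambda A_\lambda-c\,\pd_\lambda B_\lambda$ is a multiple of $B_\lambda$, which implies $D'(\lambda)=0$.

For $\lambda=1$ we have $\phi_1=j_1=\psi/2$, so $D(1)=0$. Moreover, $\pd_\lambda\phi_\lambda=0$ and $(\pd_\lambda j^0_\lambda)'\to-\frac12$ as $y\to\infty$ at $\lambda=1$. Hence $D_0'(1)=\frac14$. Finally, if $\phi_\lambda$ decays exponentially, then $V=\psi''/\psi$ and an integration by parts give
\begin{equation}\label{groundstate}
\int_0^\infty\psi^2\big|(\phi_\lambda/\psi)'\big|^2\dd y+\kappa^2\int_0^\infty|\phi_\lambda|^2\dd y=0.
\end{equation}
This forces $\Re\kappa=0$, so there are no zeros with $\Re\lambda>1$.
\end{proof}

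Put $\sigma(\lambda)=|\phi^0_\lambda(1)|+|(\phi^0_\lambda)'(1)|/(1+|\lambda|)$, where the functions are evaluated at $y=1$.

\begin{lemma}\label{LemAsymp}
The following holds, uniformly in $P$.
\begin{enumerate}
\item There is $a\in(0,\frac14)$ such that $|D_0(\lambda)|\gtrsim\sigma(\lambda)$ for $-a\le\Re\lambda\le\frac32$ with $|\lambda-1|\ge\frac14$.
\item For $\frac12\le\Re\lambda\le\frac32$ and $y\ge1$, we have $|\phi_\lambda(y)|\lesssim\sigma(\lambda)\,y\,\ee^{|\Re\kappa|y}$.
\item For $-\frac14\le\Re\lambda\le\frac12$ and $y\ge1$, we have $\ee^{\kappa y}\phi_\lambda(y)=\alpha(\lambda)+O(\sigma(\lambda)\ee^{-y})$. Here $\alpha$ is holomorphic, $|\alpha|\lesssim\sigma$, and $\alpha$ has no zeros.
\end{enumerate}
\end{lemma}
\begin{proof}
On $(0,1]$, the equation is a bounded perturbation of the one solved by $\cosh\kappa y-\frac{\sinh\kappa y}{\kappa y}$. The standard Volterra estimates \cite[Chapter 12]{Ne} give, for large $\lambda$ in the strip,
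\[
\phi^0_\lambda(1)=3\kappa^{-2}\big(\cosh\kappa+O(|\kappa|^{-1})\big),\qquad(\phi^0_\lambda)'(1)=3\kappa^{-2}\big(\kappa\sinh\kappa+O(1)\big).
\]
With \eqref{jost}, we get $D_0(\lambda)=3\kappa^{-2}(\kappa+O(1))$. This proves (1) for large $\lambda$. For bounded $\lambda$, it follows from mode stability and continuity.

For $y\ge1$ we have $|V|\lesssim\ee^{-2y}$ and
\[
\phi_\lambda(y)=\phi^0_\lambda(1)\cosh\kappa(y-1)+(\phi^0_\lambda)'(1)\frac{\sinh\kappa(y-1)}\kappa+\int_1^y\frac{\sinh\kappa(y-s)}\kappa V(s)\phi_\lambda(s)\dd s.
\]
Gr\"onwall's inequality gives (2). If $\Re\kappa\le-\frac12$, it gives $|\ee^{\kappa y}\phi_\lambda|\lesssim\sigma$. Inserting this bound into the formula yields the expansion in (3). If $\alpha(\lambda)=0$, then $\phi_\lambda$ is a multiple of the solution asymptotic to $\ee^{\kappa y}$. This contradicts \eqref{groundstate}.
\end{proof}

On the strip $-a\le\Re\lambda\le\frac12$, we define
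\[
R(\lambda)=\frac\lambda{\lambda+1}\frac{\alpha_0(\lambda)}{D_0(\lambda)},\qquad\Gamma(\lambda)=-2(\lambda-1)^2(\lambda-2)R(\lambda).
\]
The function $R$ is bounded and holomorphic, satisfies $R(\overline\lambda)=\overline{R(\lambda)}$, and vanishes only at $\lambda=0$.

\subsection{Prescribing the neutral spectrum}
Fix a finite set $\cN=-\cN\subset\RR$ with
\begin{equation}\label{nonres}
\cN\cap(\cN+\cN)=\emptyset.
\end{equation}
In particular, $0\notin\cN$. Fix $\chi\in C_c^\infty((1,2))$ with $\chi\ge0$ and $\int\chi=1$. We consider
\begin{equation}\label{Pdef}
P(y)=\frac1L\chi\Big(\frac yL\Big)\sum_{\nu\in\cN}\frac{\gamma_\nu}{\Gamma(\ii\nu)}\ee^{2\ii\nu y}+\ee^{-2L}Q(y-4L).
\end{equation}
Here $L$ is large, $\gamma=(\gamma_\nu)$ is symmetric with $|\gamma_\nu-1|\le\frac12$, and $Q\in C_c^\infty((0,1))$ is real and ranges over a bounded subset of $C^5$. All constants below are independent of $L$, $\gamma$ and $Q$. We have $\|P\|_{C^5}\lesssim1/L$ and $\int|p|\dd y\lesssim1$. In particular, the metric is $O(1/L)$-round.

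In $\{\Re\mu\ge0\}$, the function $1-\widehat\chi(\mu)$ vanishes only at $\mu=0$, and this zero is simple. It tends to $1$ at infinity in every right half-plane. So we can fix $b\in(0,1)$ such that it has no other zero in $\{\Re\mu\ge-b\}$.

\begin{proposition}\label{PropSpec}
There is a constant $C_0$ such that the following holds for large $L$.
\begin{enumerate}
\item For every symmetric family $(\lambda_\nu)$ with $|\lambda_\nu-\ii\nu|\le L^{-2}$, there is $\gamma$ with $|\gamma_\nu-1|\le C_0/L$ such that $D(\lambda_\nu)=0$ for all $\nu\in\cN$.
\item If $|\gamma_\nu-1|\le C_0/L$ for all $\nu$, then the spectrum of $\mathbf{L}$ in $\{\Re\lambda\ge-b/L\}$ consists of $\lambda=1$ and of exactly one point in each disc $|\lambda-\ii\nu|<b/L$. All these eigenvalues are algebraically simple. Moreover, for $-b/L\le\Re\lambda\le\frac12$,
\begin{equation}\label{Dapprox}
\frac{D(\lambda)}{D_0(\lambda)}=1-\sum_{\nu\in\cN}\widehat\chi\big(L(\lambda-\ii\nu)\big)+O(L^{-1}).
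\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Let $-b/L\le\Re\lambda\le\frac12$. Then $\ee^{-2\lambda y}$ is bounded on $\operatorname{supp}p$. Since $\phi_\lambda=\phi^0_\lambda$ for $y\le L$, Lemma \ref{LemAsymp} gives
\begin{equation}\label{alphaclose}
\alpha=\alpha_0+O(\sigma\ee^{-L}).
\end{equation}
With \eqref{jost}, it follows that on $\operatorname{supp}p$,
\[
\ee^{-2y}j^0_\lambda\phi_\lambda/D_0(\lambda)=\ee^{-2\lambda y}\big(R(\lambda)+O(\ee^{-L})\big).
\]
We insert this in \eqref{Dformula}. The second term of \eqref{Pdef} and the error in \eqref{papprox} contribute $O(\ee^{-2L})$. By \eqref{That},
\[
\frac{D(\lambda)}{D_0(\lambda)}=1-\sum_\nu\gamma_\nu\frac{\Gamma(\lambda)}{\Gamma(\ii\nu)}\widehat\chi\big(L(\lambda-\ii\nu)\big)+O(\ee^{-L}).
\]
We have $|\Gamma(\lambda)-\Gamma(\ii\nu)|\lesssim|\lambda-\ii\nu|(1+|\lambda|)^3$, and $\widehat\chi$ decays rapidly in $\{\Re\mu\ge-b\}$. Therefore
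\begin{equation}\label{Dgamma}
\frac{D(\lambda)}{D_0(\lambda)}=1-\sum_\nu\gamma_\nu\widehat\chi\big(L(\lambda-\ii\nu)\big)+O(L^{-1}).
\end{equation}
At $\lambda=\lambda_\nu$, the right-hand side equals $1-\gamma_\nu+O(L^{-1})$, with an error that is continuous in $\gamma$. Brouwer's fixed point theorem, applied to $(\gamma_\nu)_{\nu>0}$, gives $D(\lambda_\nu)=0$ for $\nu>0$. The case $\nu<0$ follows by complex conjugation. This proves (1).

In (2), \eqref{Dapprox} follows from \eqref{Dgamma}. For each $\lambda$, all terms of the sum but one are $O(L^{-1})$. Moreover, $|1-\widehat\chi(\mu)|\gtrsim1$ for $\Re\mu\ge-b$ and $|\mu|\ge b$. By Rouch\'e's theorem, $D$ has one simple zero in each disc and no other zero in the strip.

For $\frac12\le\Re\lambda\le\frac32$, \eqref{Dformula} and Lemma \ref{LemAsymp} give $|D-D_0|\lesssim\sigma L\ee^{-L}$. So $D$ has exactly one zero there, which is simple, by Rouch\'e's theorem on $|\lambda-1|\le\frac14$. Lemma \ref{LemEvans} completes the proof.
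\end{proof}

\subsection{Estimates for the Green function}
In this subsection, we assume that $|\gamma_\nu-1|\le C_0/L$ and $D(\ii\nu)=0$ for all $\nu\in\cN$. Let $w_\nu\in\odd$ be the solution of $\cL_{\ii\nu}w_\nu=0$ that equals $1$ at $\rho=1$. It exists because $B_{\ii\nu}$ does not vanish there. For $S\in\odd$, we define $\ell_\nu(S)$ by
\[
\operatorname{Res}_{\lambda=\ii\nu}\cL_\lambda^{-1}S=\ell_\nu(S)\,w_\nu.
\]
We put $I=[4L,4L+1]$ and use the norm
\[
\|S\|_*=\sup|S|+\int_0^\infty|S(y)-S(\infty)|\dd y,
\]
which satisfies $\|S_1S_2\|_*\lesssim\|S_1\|_*\|S_2\|_*$.

\begin{lemma}\label{LemGreen}
Let $S\in\odd$.
\begin{enumerate}
\item For $\nu\in\cN$, we have $\|w_\nu/\rho\|_*\lesssim1$ and $w_\nu=1+O(\ee^{-2y})$ for $y\ge1$.
\item For $\nu\in\cN+\cN$, we have $\|\rho^{-1}\cL_{\ii\nu}^{-1}S\|_*\lesssim\|S\|_*$. If $\operatorname{supp}S\subset I$, then
\[
\cL_{\ii\nu}^{-1}S=4R(\ii\nu)\widehat S(\ii\nu)+O(L^{-1}\|S\|_*)\quad\text{on }I.
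\]
\item For $\nu\in\cN$, we have $|\ell_\nu(S)|\lesssim L^{-1}\|S\|_*$. If $\operatorname{supp}S\subset I$, then
\[
L\,\ell_\nu(S)=(\varrho_\nu+o(1))\big(\widehat S(\ii\nu)+O(\ee^{-8L}\|S\|_*)\big)
\]
as $L\to\infty$, where $\varrho_\nu=-4R(\ii\nu)/\widehat\chi'(0)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda=\ii\nu$ with $\nu\in\cN\cup(\cN+\cN)$. The fundamental solution for the potential $V_0$ is $O(\ee^{s-y})$ for $1\le y\le s$. Duhamel's formula from $y=\infty$ therefore gives
\[
|j_\lambda-j^0_\lambda|(y)\lesssim\ee^{-y}\int_y^\infty|p(s)|\,\ee^{-s}|j_\lambda(s)|\dd s.
\]
Since $\int|p|\lesssim1$, Gr\"onwall's inequality yields $|j_\lambda-j^0_\lambda|\lesssim\ee^{-y}$, and the same bound holds for the derivative. Together with \eqref{jost} and Lemma \ref{LemAsymp}, this shows
\begin{equation}\label{AB}
A_\lambda=2^{1-\lambda}\alpha(\lambda)+O(\ee^{-y}),\qquad B_\lambda=2^{1-\lambda}\frac\lambda{\lambda+1}+O(\ee^{-2y})
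\end{equation}
for $y\ge1$. For $y\le1$ we have $|A_\lambda|\lesssim y$ and $|B_\lambda|\lesssim y^{-2}$. For $\nu\in\cN$, the function $w_\nu$ is a multiple of both $A_\lambda$ and $B_\lambda$. So (1) follows from \eqref{alphaclose} and \eqref{AB}.

Suppose first that $S(\infty)=0$. Then
\begin{equation}\label{Green}
\cL_\lambda^{-1}S(y)=\frac1{D(\lambda)}\int_0^\infty A_\lambda(\min\{y,s\})B_\lambda(\max\{y,s\})S(s)\frac{\sinh^2s}{\cosh^{2\lambda+2}s}\dd s.
\end{equation}
Indeed, this is the variation of constants formula for $\Re\lambda>1$. As $S=O(\ee^{-2s})$, both sides are meromorphic for $\Re\lambda>-\frac12$. For $s\geq1$, the weight in \eqref{Green} equals $4^\lambda\ee^{-2\lambda s}(1+O(\ee^{-2s}))$.

For $\nu\in\cN+\cN$, \eqref{nonres} and \eqref{Dapprox} give $D/D_0=1+O(L^{-1})$. By \eqref{AB}, the function $w=\cL_\lambda^{-1}S$ satisfies $|w|\lesssim\rho\|S\|_*$ and $|w(y)-w(\infty)|\lesssim\ee^{-y}\|S\|_*$. For $y,s\in I$, the kernel in \eqref{Green} equals $4R(\lambda)\ee^{-2\lambda s}+O(L^{-1})$. This proves (2).

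For $\nu\in\cN$, the residue of \eqref{Green} is
\[
\ell_\nu(S)=\frac{A_\lambda(\infty)B_\lambda(\infty)}{D'(\lambda)}\int_0^\infty w_\nu S\frac{\sinh^2s}{\cosh^{2\lambda+2}s}\dd s.
\]
Cauchy's estimate applied to \eqref{Dapprox} gives $D'(\ii\nu)/D_0(\ii\nu)=-L\widehat\chi'(0)+O(1)$. This proves (3).

For general $S$, subtract a multiple of $\cL_\lambda\rho$. This function has the value $\lambda^2+3\lambda-2\ne0$ at $\rho=1$, and $\|\cL_\lambda\rho\|_*\lesssim1$ by \eqref{Kprime}. Since $\ell_\nu(\cL_{\ii\nu}\rho)=0$, the bounds carry over.
\end{proof}

\section{Nonlinear analysis}\label{SecNonlin}
\subsection{Invariant manifolds}\label{SubsecInv}
Fix $L$ and $Q$, and let $\gamma^0$ satisfy the assumptions of Lemma \ref{LemGreen}. Let $\mathbf{L}$ be the linearization for $\gamma=\gamma^0$. By Proposition \ref{PropSpec}, we have a spectral decomposition $\cH^3=\cH_u\oplus\cH_c\oplus\cH_s$, with projections $\mathbf{P}_u,\mathbf{P}_c,\mathbf{P}_s$. The space $\cH_c$ belongs to the eigenvalues $\ii\cN$, the semigroup decays exponentially on $\cH_s$, and $\cH_u$ is spanned by the time translation mode
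\[
\mathbf{t}=\big(\rho\pd_\rho f,\ (1+\rho\pd_\rho)\rho\pd_\rho f\big).
\]
For $\gamma$ near $\gamma^0$, the perturbation $\mathbf{w}=\mathbf{u}-\mathbf{f}_\gamma$ satisfies $\pd_\tau\mathbf{w}=\mathbf{L}\mathbf{w}+\mathbf{N}(\mathbf{w},\gamma)$. Here $\mathbf{N}$ is smooth, $\mathbf{N}(0,\gamma)=0$, and $\pd_{\mathbf{w}}\mathbf{N}(0,\gamma^0)=0$.

We use the following standard facts for such equations \cite{VI,CLL,CHT}. Let $\eta>0$. After a modification of $\mathbf{N}$ outside a small ball, which does not depend on $\gamma$, the following holds for $\gamma$ near $\gamma^0$.
\begin{enumerate}
\item[(M1)] There is an invariant center manifold $\cW^c\ni0$. It is the graph over $\cH_c$ of a function that is $C^5$ jointly in the point and in $\gamma$.
\item[(M2)] There is a forward invariant center-stable manifold $\cW^{cs}\supset\cW^c$. It is the graph of a function $\mathbf{h}:\cH_c\oplus\cH_s\to\cH_u$ with Lipschitz constant at most $\eta$.
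\item[(M3)] There is a homeomorphism $\mathbf{J}:\cW^c\times\cH_s\to\cW^{cs}$ with $\mathbf{P}_s\mathbf{J}(\mathbf{b},\mathbf{s})=\mathbf{s}$ and $\mathbf{J}(\mathbf{b},\mathbf{P}_s\mathbf{b})=\mathbf{b}$. The solutions starting at $\mathbf{J}(\mathbf{b},\mathbf{s})$ and at $\mathbf{b}$ differ by at most $C\ee^{-\omega\tau}\|\mathbf{s}-\mathbf{P}_s\mathbf{b}\|$, for some $\omega>0$.
\end{enumerate}

By \eqref{nonres}, there are no quadratic resonances. So there are symmetric coordinates $z=(z_\nu)_{\nu\in\cN}$ on $\cW^c$ near $0$ in which the flow takes the normal form
\begin{equation}\label{NF}
\pd_\tau z_\nu=\lambda_\nu(\gamma)z_\nu+\sum_{\nu_1+\nu_2+\nu_3=\nu}G^\gamma_{\nu_1\nu_2\nu_3}z_{\nu_1}z_{\nu_2}z_{\nu_3}+O(|z|^4),
\end{equation}
see \cite[Chapter 3]{HI}. Here $\lambda_\nu(\gamma)$ is the eigenvalue near $\ii\nu$, and the sum runs over ordered triples in $\cN$. The coefficients are continuous in $\gamma$, and the derivative of the remainder is $O(|z|^3)$, uniformly in $\gamma$.

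To compute the coefficients for $\gamma=\gamma^0$, insert $w=\sum z_\nu w_\nu+\sum z_{\nu_1}z_{\nu_2}w_{\nu_1\nu_2}+\dots$ into the equation. Its nonlinear part is $-\rho^{-2}(\frac12K''(f)w^2+\frac16K'''(f)w^3+\dots)$. Comparing coefficients gives, with $\nu=\nu_1+\nu_2+\nu_3$,
\begin{align}
w_{\nu_1\nu_2}&=-\tfrac12\cL_{\ii(\nu_1+\nu_2)}^{-1}\big(\rho^{-2}K''(f)w_{\nu_1}w_{\nu_2}\big),\label{w2}\\
G^{\gamma^0}_{\nu_1\nu_2\nu_3}&=-\ell_\nu\big(\rho^{-2}K''(f)w_{\nu_1\nu_2}w_{\nu_3}+\tfrac16\rho^{-2}K'''(f)w_{\nu_1}w_{\nu_2}w_{\nu_3}\big).\label{G3}
\end{align}

\subsection{Prescribing the cubic terms}
\begin{definition}
A cubic vector field $G$ is \emph{admissible} if
\begin{equation}\label{admissible}
G_\nu(z)=\sum_{\nu_1+\nu_2+\nu_3=\nu}\big(\beta_\nu\,\xi_{\nu_1+\nu_2}+c_\nu\big)z_{\nu_1}z_{\nu_2}z_{\nu_3}
\end{equation}
for symmetric families $\beta,c$ on $\cN$ and $\xi$ on $\cN+\cN$ with $\xi_0=0$.
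\end{definition}

\begin{proposition}\label{PropCubic}
Let $G$ be admissible. There is a family $Q=Q_L$, bounded in $C^5$, such that as $L\to\infty$,
\[
L\ee^{-12L}G^{\gamma^0}_{\nu_1\nu_2\nu_3}\to\beta_\nu\,\xi_{\nu_1+\nu_2}+c_\nu,
\]
uniformly for all $\gamma^0$ that satisfy the assumptions of Lemma \ref{LemGreen}.
\end{proposition}
\begin{proof}
Let $P_2=\ee^{-2L}Q(\,\cdot\,-4L)$, and define the functions
\[
l_2=\tfrac1{16}\ee^{2y}(\mathcal{T}P_2)',\qquad l_3=\tfrac14\ee^{2y}l_2',
\]
which are supported in $I$. We obtain $K''(f)$ and $K'''(f)$ by applying $(f')^{-1}\pd_y$ to \eqref{Kprime}. For $y\geq2$ we have $(f')^{-1}=\frac14\ee^{2y}(1+O(\ee^{-2y}))$, and this expansion may be differentiated. Since the first term of \eqref{Pdef} is supported in $y\le2L$, \eqref{papprox} gives
\begin{equation}\label{sizes}
\begin{aligned}
\|l_2\|_*&\lesssim\ee^{6L},&\qquad\|K''(f)-l_2\|_*&\lesssim\ee^{4L},\\
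\|l_3\|_*&\lesssim\ee^{14L},&\|K'''(f)-l_3\|_*&\lesssim\ee^{8L}.
\end{aligned}
\end{equation}
Integration by parts and \eqref{That} yield
\begin{align*}
\widehat{l_2}(\lambda)&=\tfrac14(\lambda-1)(\lambda-2)^2(\lambda-3)\,\ee^{6L}\ee^{-8\lambda L}\,\widehat Q(\lambda-1),\\
\widehat{l_3}(\lambda)&=\tfrac18(\lambda-1)(\lambda-2)(\lambda-3)^2(\lambda-4)\,\ee^{14L}\ee^{-8\lambda L}\,\widehat Q(\lambda-2).
\end{align*}
The polynomial factors do not vanish on the imaginary axis, and exponentials with distinct exponents are linearly independent on $(0,1)$. So, for any symmetric families $m_2$ and $m_3$, we can choose a real $Q_L$ in a bounded subset of a fixed finite-dimensional space such that
\[
\widehat{l_2}(\ii\nu)=\ee^{6L}m_2(\nu),\qquad\widehat{l_3}(\ii\nu)=\ee^{12L}m_3(\nu)
\]
for all $\nu\ne0$ in $\cN\cup(\cN+\cN)$. Put $m_2(0)=0$.

We now apply Lemma \ref{LemGreen}. By \eqref{w2} and \eqref{sizes}, we have $\|w_{\nu_1\nu_2}/\rho\|_*\lesssim\ee^{6L}$ and
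\[
w_{\nu_1\nu_2}=-2\ee^{6L}\big(R(\ii(\nu_1+\nu_2))\,m_2(\nu_1+\nu_2)+o(1)\big)\quad\text{on }I.
\]
This includes the case $\nu_1+\nu_2=0$, because $R(0)=0$.

In \eqref{G3}, replacing $K''(f)$ by $l_2$ and $K'''(f)$ by $l_3$ causes an error $O(L^{-1}\ee^{10L})$. On $I$, the functions $w_\nu$ and $\rho$ equal $1+O(\ee^{-8L})$. Hence the term with $l_3$ equals
\[
-\tfrac16L^{-1}(\varrho_\nu+o(1))\big(\ee^{12L}m_3(\nu)+O(\ee^{6L})\big).
\]
Adding the term with $l_2$, we find
\[
L\ee^{-12L}G^{\gamma^0}_{\nu_1\nu_2\nu_3}\to\varrho_\nu\Big(2m_2(\nu)\,R(\ii(\nu_1+\nu_2))\,m_2(\nu_1+\nu_2)-\tfrac16m_3(\nu)\Big).
\]
It remains to take $m_2(\nu)=\beta_\nu/\varrho_\nu$ and $m_3(\nu)=-6c_\nu/\varrho_\nu$ on $\cN$, and $m_2(\nu)=\xi_\nu/(2R(\ii\nu))$ on $(\cN+\cN)\setminus\{0\}$. These choices are compatible by \eqref{nonres}.
\end{proof}

\subsection{The amplitude equations}
\begin{proposition}\label{PropAmp}
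Let $G$ be admissible, let $\mu_\nu=\mu_{-\nu}$ be real, let $\varepsilon_1>0$, and let $\mathcal{K}$ be a compact set of symmetric families. For every large $L$, there are $\gamma^0$ and sequences $\delta\to0$, $\gamma\to\gamma^0$ such that the flow on $\cW^c$ is given, in coordinates $Z$ proportional to $z/\sqrt\delta$, by
\begin{equation}\label{amplitude}
\pd_\tau Z_\nu=\ii\nu Z_\nu+\delta\big(\mu_\nu Z_\nu+G_\nu(Z)+\mathcal{R}_\nu(Z)\big),
\end{equation}
where $\mathcal{R}(0)=0$ and $\|\mathcal{R}\|_{C^1(\mathcal{K})}<\varepsilon_1$.
\end{proposition}
\begin{proof}
Take $Q=Q_L$ from Proposition \ref{PropCubic}. For small $\delta$, Proposition \ref{PropSpec} gives $\gamma$ with $\lambda_\nu(\gamma)=\ii\nu+\delta\mu_\nu$. Along a sequence $\delta\to0$, these parameters converge to some $\gamma^0$, which satisfies the assumptions of Lemma \ref{LemGreen}. Substitute $z=\sqrt{\delta L}\,\ee^{-6L}Z$ in \eqref{NF}. As $\delta\to0$, the remainder $\mathcal{R}$ converges in $C^1(\mathcal{K})$ to the cubic field with coefficients $L\ee^{-12L}G^{\gamma^0}_{\nu_1\nu_2\nu_3}-\beta_\nu\xi_{\nu_1+\nu_2}-c_\nu$. These are small for large $L$.
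\end{proof}

\section{Proof of the main results}\label{SecProof}
\subsection{Adjusting the blowup time}
In the situation of Proposition \ref{PropAmp}, we identify points of $\cW^c$ with their coordinates $Z$.

\begin{proposition}\label{PropData}
Fix $L$ and let $\delta$ be small. Let $\mathcal{B}\subset\cW^c$ be an open set whose forward orbits remain in $\mathcal{K}$, and let $\Sigma\subset\mathcal{B}$ be compact and invariant. Then the orbits in $\mathbf{f}+\Sigma$ are rescalings of smooth solutions of \eqref{WM}. Moreover, there are an open set $\mathcal{U}\subset\cH^4_2$, which contains all data whose restriction to $[0,1]$ lies in $\mathbf{f}+\Sigma$, and continuous maps $T:\mathcal{U}\to(\frac12,\frac32)$ and $\mathbf{b}:\mathcal{U}\to\mathcal{B}$ with the following properties.
\begin{enumerate}
\item The solution with data $\mathbf{d}\in\mathcal{U}$ blows up at the self-similar rate at time $T=T(\mathbf{d})$. The difference between $\mathbf{u}_T(\tau)-\mathbf{f}$ and the orbit of $\mathbf{b}(\mathbf{d})$ is $O(\ee^{-\omega\tau})$ in $\cH^3$, uniformly in $\mathbf{d}$.
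\item If $\mathbf{d}\in\mathcal{U}$ and $\mathbf{b}^i\to\mathbf{b}(\mathbf{d})$, then there are $\mathbf{d}^i\to\mathbf{d}$ such that, for large $i$, the difference $\mathbf{d}^i-\mathbf{d}$ is smooth, $T(\mathbf{d}^i)=T(\mathbf{d})$, and $\mathbf{b}(\mathbf{d}^i)=\mathbf{b}^i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Points of $\mathcal{K}$ have norm $O(\sqrt\delta)$ in $\cH^3$, so they lie in the ball where $\mathbf{N}$ is not modified. An orbit $\mathbf{w}$ in $\Sigma$ is bounded for all $\tau\in\RR$. Hence
\[
\mathbf{w}(\tau)=\int_{-\infty}^\tau\mathbf{S}_0(\tau-s)\big(\mathbf{F}(\mathbf{f}+\mathbf{w}(s))-\mathbf{F}(\mathbf{f})\big)\dd s.
\]
By \eqref{smoothing} and induction, $\mathbf{w}$ is smooth, and $\|\mathbf{w}(\tau)\|_{\cH^4}=O(\sqrt\delta)$.

For $\mathbf{d}=(u_0,u_1)\in\cH^4_2$ and $T\in(\frac12,\frac32)$, the initial value of $\mathbf{u}_T-\mathbf{f}$ is
\[
\mathbf{U}(\mathbf{d},T)=\big(u_0(T\,\cdot\,),\,Tu_1(T\,\cdot\,)\big)-\mathbf{f}.
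\]
This is a $C^1$ map into $\cH^3$. Let $\mathbf{d}^0$ restrict to a point of $\mathbf{f}+\Sigma$. The $\cH^4$ bound shows that $\pd_T\mathbf{U}(\mathbf{d}^0,1)=\mathbf{t}+o(1)$ as $\delta\to0$. Consider the coordinate of
\[
\mathbf{P}_u\mathbf{U}(\mathbf{d},T)-\mathbf{h}\big((\mathbf{P}_c+\mathbf{P}_s)\mathbf{U}(\mathbf{d},T)\big)
\]
with respect to $\mathbf{t}$. It vanishes at $(\mathbf{d}^0,1)$, and by (M2) it increases in $T$ with slope at least $\frac12$ near this point. So it has a locally unique zero $T(\mathbf{d})$, which is continuous near $\mathbf{d}^0$.

By (M3), $\mathbf{U}(\mathbf{d},T(\mathbf{d}))=\mathbf{J}(\mathbf{b},\mathbf{s})$ with $\mathbf{b}$ and $\mathbf{s}$ continuous in $\mathbf{d}$. For $\mathbf{d}$ near $\mathbf{d}^0$, we have $\mathbf{b}\in\mathcal{B}$, and $\mathbf{s}-\mathbf{P}_s\mathbf{b}$ is small. So the solution stays in the ball where $\mathbf{N}$ is not modified, and it approaches the orbit of $\mathbf{b}$ exponentially. Since $\pd_\rho f(0)=2$ and $\cH^3$ controls $\pd_\rho w_1(0)$, it blows up at the self-similar rate. Let $\mathcal{U}$ be the union of these neighborhoods. The maps $T$ and $\mathbf{b}$ agree on overlaps, because $T$ is the first blowup time at $r=0$. This proves (1).

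For (2), note that $\mathbf{J}(\mathbf{b}^i,\mathbf{s})-\mathbf{J}(\mathbf{b},\mathbf{s})$ tends to zero in the finite-dimensional space $\cH_u\oplus\cH_c$, which consists of smooth functions. Extend these differences smoothly beyond $\rho=1$ by a fixed linear operator, undo the scaling by $T(\mathbf{d})$, and add them to $\mathbf{d}$. The local uniqueness of $T$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{ThmDSS}}
Take $\cN=\{\pm\Omega\}$, $\mu_\nu=1$, $\beta=0$, $\xi=0$ and $c_\nu=-\frac13$. Choose $L$ so large that the metric is $\varepsilon$-round and Proposition \ref{PropAmp} applies with $\mathcal{K}=\{|Z|\le2\}$ and a small $\varepsilon_1$. For $Z=Z_\Omega$, Eq.~\eqref{amplitude} reads
\[
\pd_\tau Z=\ii\Omega Z+\delta\big(Z-|Z|^2Z+\mathcal{R}(Z)\big),\qquad|\mathcal{R}(Z)|\le\varepsilon_1|Z|.
\]
By Lemma \ref{LemRot}, there is a normally attracting invariant circle $\Sigma'$ near $|Z|=1$. On it, $\pd_\tau\arg Z=\Omega+O(\delta)$. So $\Sigma'$ is a periodic orbit with minimal period $2\pi/\Omega+O(\delta)$. Moreover,
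\[
\big|\pd_\tau|Z|^2-2\delta|Z|^2(1-|Z|^2)\big|\le2\delta\varepsilon_1|Z|^2.
\]
Hence the disc $\mathcal{B}=\{|Z|<2\}$ is forward invariant, and every nonzero orbit in it enters the neighborhood of $\Sigma'$ provided by Lemma \ref{LemRot}. Such an orbit therefore converges exponentially to a time shift of the periodic orbit.

Apply Proposition \ref{PropData} with $\Sigma=\Sigma'\cup\{0\}$, and let $\mathcal{U}'=\{\mathbf{d}\in\mathcal{U}:\mathbf{b}(\mathbf{d})\ne0\}$. This set is open, and it is dense in $\mathcal{U}$ by part (2) of the proposition.\qed

\subsection{Proof of Theorem \ref{ThmUniv}}
Proposition \ref{PropNetwork} gives a vector field $\mathcal{G}$, which commutes with an action of $\TT^n$, and a normally attracting manifold $\Sigma_0$. It also gives an equivariant map $\Theta$ that identifies $\Sigma_0$ with $M\times\TT^n$ and sends $\mathcal{G}$ to a field $\frac\varepsilon2$-close to $(X,0)$ in $C^1$. Let $\mathcal{K}$, $\mathcal{B}$ and the admissible size of the perturbation be as in Lemma \ref{LemRot}.

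By Lemma \ref{LemAdm}, $\mathcal{G}$ is arbitrarily close in $C^1(\mathcal{K})$ to a field of the form $\mu Z+G(Z)$ with $G$ admissible, after a diagonal rescaling of the coordinates. The term $\ii\nu Z_\nu$ in \eqref{amplitude} generates the action of $\vartheta=\Omega\tau$. Proposition \ref{PropAmp} therefore gives an $\varepsilon$-round metric for which the flow on $\cW^c$ has the form \eqref{rotsystem}, with $\mathcal{R}$ and $\delta$ as small as we like.

Let $\Sigma$ be the invariant manifold from Lemma \ref{LemRot}. It is $C^1$-close to $\Sigma_0$, so $\Theta|_\Sigma$ is a $C^1$ diffeomorphism onto $M\times\TT^n$. Put $\mathbf{E}=\mathbf{f}+(\Theta|_\Sigma)^{-1}$. By equivariance, $\Theta$ sends the vector field on $\Sigma$ to $(0,\Omega)+\delta Y$, where
\[
Y=\big(\mathrm{d}\Theta(\mathcal{G}+\mathcal{R})\big)\circ(\Theta|_\Sigma)^{-1}.
\]
For small $\mathcal{R}$, we have $\|Y-(X,0)\|_{C^1}<\varepsilon$. For small $\delta$, there are no fixed points.

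Now apply Proposition \ref{PropData}. Define $x_\infty$ as the composition of $\mathbf{b}$, the asymptotic phase map $\mathcal{B}\to\Sigma$, and $\Theta$. Each of these maps is continuous and open. The composition is onto, because $\mathcal{U}$ contains extensions of all points of $\mathbf{f}+\Sigma$.\qed

\subsection{Proof of Corollary \ref{CorChaos}}
Let $X$ generate the geodesic flow on the unit tangent bundle $M$ of a closed hyperbolic surface. Its time-$s$ map with $s=\log4$ expands a line bundle $E^u$ by the factor $4$ and does not expand the orthogonal complement. We may assume that $\varepsilon$ is small. Passing to the variable $\vartheta-\Omega\tau$ shows that $\Psi_{s/\delta}$ is the composition of a translation of $\TT^n$ and a map that is $O(\varepsilon)$-close in $C^1$ to this time-$s$ map times the identity. The constant does not depend on $n$ or $\delta$.

Decompose tangent vectors of $M\times\TT^n$ as $v=v^u+v^\perp$ with $v^u\in E^u$. Then $\Psi_{s/\delta}$ preserves the cones $\{|v^\perp|\le|v^u|\}$ and multiplies $|v^u|$ in them by at least $3$. This gives the positive Lyapunov exponent.

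Let $x=x_\infty(\mathbf{d})$, and take an arbitrarily short curve through $x$ that is tangent to the cones. Its iterates are tangent to the cones, and their lengths tend to infinity. In a small chart, the coordinate along $E^u$ changes monotonically along such a curve, at a rate comparable to arc length. So a long curve of this kind cannot lie in a ball of some fixed small radius. This yields $x^i\to x$ and $\tau_i\to\infty$ such that the distance between $\Psi_{\tau_i}(x^i)$ and $\Psi_{\tau_i}(x)$ is bounded below, independently of $x$.

Since the asymptotic phase map is open, Proposition \ref{PropData} gives $\mathbf{d}^i\to\mathbf{d}$ with $x_\infty(\mathbf{d}^i)=x^i$, the same blowup time, and smooth differences. The claim follows, because $\mathbf{E}$ is an embedding and the convergence in Theorem \ref{ThmUniv} is uniform on $\mathcal{U}$.\qed

\appendix
\section{Arbitrary dynamics in the amplitude equations}\label{App}
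\subsection{Persistence under fast rotation}
A compact invariant $C^1$ submanifold $\Sigma_0$ of a diffeomorphism is \emph{normally attracting} if the derivative contracts the normal bundle, and does so more strongly than it contracts any tangent vector at the same point. For a flow, we require this of some time-$s$ map.

We use the persistence theorem of \cite{Fe71} and \cite[Theorem 4.1]{HPS}. There is a neighborhood of $\Sigma_0$ in which every sufficiently $C^1$-close map has a normally attracting manifold $\Sigma$, and $\Sigma$ tends to $\Sigma_0$ in $C^1$ as the perturbation tends to zero. This neighborhood is fibered by stable leaves. They define a continuous open \emph{asymptotic phase map} onto $\Sigma$, and each orbit approaches the orbit of its phase at a uniform exponential rate.

\begin{lemma}\label{LemRot}
Let $\TT^n$ act linearly and isometrically on a Euclidean space, and let $\mathcal{J}$ generate a one-parameter subgroup. Let $\mathcal{G}$ be a smooth equivariant vector field with a $\TT^n$-invariant normally attracting manifold $\Sigma_0$, and let $\mathcal{K}$ be a compact neighborhood of $\Sigma_0$. There is an open neighborhood $\mathcal{B}$ of $\Sigma_0$ such that, if $\|\mathcal{R}\|_{C^1(\mathcal{K})}$ is small, then for every $\delta>0$ the flow of
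\begin{equation}\label{rotsystem}
\pd_\tau Z=\mathcal{J}Z+\delta\big(\mathcal{G}(Z)+\mathcal{R}(Z)\big)
\end{equation}
has a normally attracting manifold $\Sigma\subset\mathcal{B}$ with an asymptotic phase map on $\mathcal{B}$. Forward orbits of $\mathcal{B}$ remain in $\mathcal{K}$. As $\mathcal{R}\to0$, we have $\Sigma\to\Sigma_0$ in $C^1$, uniformly in $\delta$.
\end{lemma}
\begin{proof}
Let $\Phi$ be a time-$s$ map of $\mathcal{G}$ for which $\Sigma_0$ is normally attracting. In the variable $\ee^{-\mathcal{J}\tau}Z$ and the time $\delta\tau$, Eq.~\eqref{rotsystem} is a nonautonomous perturbation of $\mathcal{G}$, of size $\|\mathcal{R}\|_{C^1}$. By Gr\"onwall's inequality, the time-$s/\delta$ map of \eqref{rotsystem} is $C^1$-close to $\vartheta\circ\Phi$ for some $\vartheta\in\TT^n$, uniformly in $\delta$.

The manifold $\Sigma_0$ is normally attracting for all maps $\vartheta\circ\Phi$, and these form a compact family. So the persistence theorem applies uniformly and gives $\Sigma$. For $0\le\tau\le s/\delta$, the time-$\tau$ image of $\Sigma$ is close to $\Sigma_0$ and invariant under the time-$s/\delta$ map. It is therefore equal to $\Sigma$. At these intermediate times, orbits starting near $\Sigma_0$ stay in $\mathcal{K}$, and distances grow by at most a fixed factor.
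\end{proof}

\subsection{A network of oscillators}
Let $m<n$. Below, the index $l$ runs over $1,\dots,m$ and the index $j$ over $m+1,\dots,n$. For complex variables $Z_l,Z_j,\zeta_j$, put $x=(|Z_l|^2)_l\in\RR^m$ and let $\mathcal{G}$ be the vector field
\begin{equation}\label{network}
\begin{aligned}
\dot Z_l&=Z_l\sum_ja_{lj}|Z_j|^2,\\
\dot Z_j&=\Lambda Z_j\big(d_j+k_j\cdot x-|\zeta_j|^2\big),\\
\dot\zeta_j&=\Lambda\big(Z_j^3-\zeta_j\big),
\end{aligned}
\end{equation}
where $a_{lj},d_j\in\RR$, $k_j\in\RR^m$ and $\Lambda>0$. It commutes with the action of $\vartheta\in\TT^n$ that multiplies $Z_l$, $Z_j$ and $\zeta_j$ by $\ee^{\ii\vartheta_l}$, $\ee^{\ii\vartheta_j}$ and $\ee^{3\ii\vartheta_j}$.

\begin{proposition}\label{PropNetwork}
Let $X$ be a smooth vector field on a closed manifold $M$, and let $\varepsilon>0$. There is a system \eqref{network} with a $\TT^n$-invariant normally attracting manifold $\Sigma_0$, and a smooth equivariant map $\Theta$ from a neighborhood of $\Sigma_0$ to $M\times\TT^n$, with the following property. The restriction $\Theta|_{\Sigma_0}$ is a diffeomorphism that sends $\mathcal{G}$ to $(X_1,0)$, where $\|X_1-X\|_{C^1}<\varepsilon$.
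\end{proposition}
\begin{proof}
Embed $M$ in the open cube $(1,2)^m$, and let $\operatorname{pr}$ be the nearest point projection onto $M$. Choose a smooth vector field $\widetilde X$ on the closed cube that equals $X(\operatorname{pr}x)-C(x-\operatorname{pr}x)$ near $M$. For large $C$, the manifold $M$ is normally attracting for $\widetilde X$.

Consider the functions $(d+k\cdot x)^{1/3}$ with $d+k\cdot x>0$ on the cube. The $C^1$ closure of their span contains all derivatives of $(1+s\,k\cdot x)^{1/3}$ at $s=0$. So it contains all powers $(k\cdot x)^i$, and hence all polynomials. We can thus choose $n$, $a_{lj}$, $d_j$ and $k_j$ such that the vector field
\begin{equation}\label{slow}
\dot x_l=2x_l\sum_ja_{lj}I_j(x)^{1/3},\qquad I_j(x)=d_j+k_j\cdot x>0,
\end{equation}
is as close to $\widetilde X$ in $C^1$ as we like.

In \eqref{network}, the phases of $Z_l$ and $Z_j$ are constant. The variables $x$, $r_j=|Z_j|$ and $s_j=\zeta_j\ee^{-3\ii\arg Z_j}$ satisfy
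\[
\dot x_l=2x_l\sum_ja_{lj}r_j^2,\qquad\dot r_j=\Lambda r_j\big(I_j(x)-|s_j|^2\big),\qquad\dot s_j=\Lambda(r_j^3-s_j).
\]
For fixed $x$, the last two equations have the equilibrium $r_j=I_j^{1/6}$, $s_j=I_j^{1/2}$. After division by $\Lambda$, their linearization has the eigenvalue $-1$ in the direction $\operatorname{Im}s_j$. In the variables $(r_j,\Re s_j)$, it has trace $-1$ and determinant $6I_j>0$. So the equilibrium is exponentially stable.

By Fenichel's theorem on slow manifolds \cite{Fe79}, for large $\Lambda$ there is a locally invariant $C^2$ graph over a neighborhood of $M$. It attracts at a rate comparable to $\Lambda$, and the flow on it converges in $C^1$ to \eqref{slow} as $\Lambda\to\infty$. By persistence, this graph contains a normally attracting manifold $M_1$ whose projection to the variable $x$ is $C^1$-close to $M$. For large $\Lambda$, $M_1$ is also normally attracting in the space of all variables $(x,r,s)$.

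Take $\Sigma_0=M_1\times\TT^n$ and $\Theta=(\operatorname{pr}x,\arg Z_1,\dots,\arg Z_n)$.
\end{proof}

Choose rationally independent $\Omega_1,\dots,\Omega_n>0$ and put
\[
\cN=\{\pm\Omega_l\}\cup\{\pm\Omega_j\}\cup\{\pm3\Omega_j\}.
\]
In the basis $\Omega_1,\dots,\Omega_n$, the elements of $\cN$ have odd coefficient sum. So \eqref{nonres} holds.

\begin{lemma}\label{LemAdm}
For $\eta>0$, identify $Z_{\Omega_l}=Z_l$, $Z_{\Omega_j}=Z_j$ and $Z_{3\Omega_j}=\eta\zeta_j$. There are real $\mu_\nu=\mu_{-\nu}$ and an admissible $G$ such that, in the variables $(Z_l,Z_j,\zeta_j)$, the field $\mu Z+G(Z)$ equals $\mathcal{G}+O(\eta)$ in $C^1$ on compact sets.
\end{lemma}
\begin{proof}
We specify the coefficients at the listed frequencies and extend them by symmetry. Put
\[
\begin{array}{c|ccc}
\nu&\mu_\nu&\beta_\nu&c_\nu\\\hline
\Omega_l&0&\ii&0\\
\Omega_j&\Lambda d_j&\ii&0\\
3\Omega_j&-\Lambda&0&\Lambda\eta
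\end{array}
\]
and
\[
\xi_{\Omega_l+\Omega_j}=-\tfrac\ii4(a_{lj}+\Lambda k_{jl}),\qquad\xi_{\Omega_l-\Omega_j}=-\tfrac\ii4(a_{lj}-\Lambda k_{jl}),\qquad\xi_{4\Omega_j}=\frac{\ii\Lambda}{2\eta^2},
\]
where $k_{jl}$ are the components of $k_j$. All other values of $\xi$ are zero.

Each frequency in the support of $\xi$ is a sum of two elements of $\cN$ in exactly one way, up to order. By rational independence, \eqref{admissible} becomes
\begin{align*}
G_{\Omega_l}&=2\ii Z_l\sum_j\big(\xi_{\Omega_l+\Omega_j}+\xi_{\Omega_l-\Omega_j}\big)|Z_j|^2=Z_l\sum_ja_{lj}|Z_j|^2,\\
G_{\Omega_j}&=2\ii Z_j\Big(\sum_l\big(\xi_{\Omega_l+\Omega_j}+\overline{\xi_{\Omega_l-\Omega_j}}\big)|Z_l|^2+\xi_{4\Omega_j}\eta^2|\zeta_j|^2\Big)=\Lambda Z_j\big(k_j\cdot x-|\zeta_j|^2\big).
\end{align*}
The triples with sum $3\Omega_j$ are $(\Omega_j,\Omega_j,\Omega_j)$ and the permutations of $(3\Omega_j,\nu,-\nu)$. Each of the latter contributes a factor $\eta\zeta_j$. Hence $G_{3\Omega_j}=\Lambda\eta(Z_j^3+O(\eta))$, and division by $\eta$ gives the third equation of \eqref{network} up to $O(\eta)$.
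\end{proof}

\end{document}
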